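\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\setkomafont{sectioning}{\normalcolor\bfseries}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sM}{\mathsf{M}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
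\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{rem*}{Remark}

\title{The attainable set of the many-body Schrödinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ fermions or bosons on a compact manifold of dimension $d$, with a smooth, non-degenerate pair interaction. We prove that any two smooth wavefunctions of equal norm are joined exactly, in finite time, by the flow of a smooth one-body potential $V(t,x)$. Among analytic interactions, this holds if and only if the interaction is not itself a one-body potential. In Sobolev spaces of order less than $(N-1)d/2$, on the other hand, the attainable set is meagre.
\end{abstract}

\section{Introduction}

Which wavefunctions of $N$ interacting particles can be produced from a given one by an external potential? We study this question for the equation
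\begin{equation}\label{eq:SE}
\left\{
\begin{aligned}
\ui\partial_t\psi_V&=\Big(-\Delta+\sum_{i<j}w(x_i,x_j)+\sum_{j=1}^N V(t,x_j)\Big)\psi_V\\
\psi_V(0)&=\psi_0,
\end{aligned}
\right.
\end{equation}
in which the interaction $w$ is prescribed, while the real \emph{one-body} potential $V$ and the final time may be chosen freely.

The classical results on such attainable sets are negative. Ball, Marsden and Slemrod~\cite{BMS} proved that a control $u(t)B$, with a fixed bounded operator $B$, can only reach a countable union of compact sets. For the Schrödinger equation on $\R^d$, Lampart~\cite{Lampart} showed that this remains true if all potentials in $L^p_{\mathrm{loc}}(\R,L^\infty)$, $p>1$, are admitted. His proof rests on local smoothing and, as he points out, does not apply to compact manifolds.

On compact configuration spaces there are positive results. Local exact controllability was proved by Beauchard~\cite{Bea} and by Beauchard and Laurent~\cite{BL1,BL2}, for one particle in one or two dimensions. Global exact controllability is known in one dimension: for one particle by Nersesyan~\cite{Ner10}, for several non-interacting particles by Morancey and Nersesyan~\cite{MN}, and recently for non-linear equations on the circle~\cite{Ner26}. In arbitrary dimension there is an extensive theory of approximate controllability, see e.g.~\cite{CMSB,Ner10,BP,BDP}.

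We know of no exact result for interacting particles, and there are reasons to doubt that one should hold. The target is a function of $Nd$ variables, whereas the control is a function of only $d+1$ variables. Moreover, $V$ alone maps Slater determinants to Slater determinants, so all correlations must be created by $w$, which can be neither changed nor reversed. For finitely many qubits, a fixed interaction and one-body operations are known to suffice~\cite{DNBT}. Here, however, infinitely many coefficients of the wavefunction have to be adjusted within a finite time.

We show that this can be done. On any compact manifold, in particular on the torus of any dimension, and for any $N$, the set attainable from a smooth state by smooth potentials consists of \emph{all} smooth states with the same norm and statistics (Theorem~\ref{thm:main}). The interaction is assumed to be smooth and to satisfy a non-degeneracy condition, which is also necessary if $w$ is analytic. Exact controllability likewise holds in Sobolev spaces of high order. This order must grow at least linearly with $N$, since below $(N-1)d/2$ the attainable set is again meagre, now because of entanglement instead of dispersion (Proposition~\ref{prop:meagre}).

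The question also arises in time-dependent density functional theory. There the potential is regarded as a functional of the density and of the initial state; on the torus this has recently been justified by Lauritsen, Lewin and Oldenburg~\cite{LLO}. Maitra, Burke and Woodward~\cite{MBW} argued that the dependence on the initial state can be traded for a dependence on a ``pseudo-prehistory'' of the density, provided that this state can be evolved from a ground state. For the interactions considered here, Theorem~\ref{thm:main} shows that every smooth state can be so evolved.

\section{Results}

Let $M$ be a compact, connected, smooth Riemannian manifold without boundary, of dimension $d\geq1$, and let $X=M^N$. We denote by $\cH\subset L^2(X)$ either the space of antisymmetric or the space of symmetric functions, and by $\cS$ its unit sphere. The interaction is a function $w\in C^\infty(M\times M,\R)$ with $w(x,y)=w(y,x)$. For a function $F$ on $M^l$, $l\leq N$, we write
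\[
\widehat F(x)=\sum_{j_1,\dots,j_l\text{ distinct}}F(x_{j_1},\dots,x_{j_l}),\qquad x\in X,
\]
so that the Hamiltonian in~\eqref{eq:SE} is $-\Delta+W+\widehat V(t)$ with $W=\frac12\widehat w$. All potentials are real. For $V\in L^1_{\mathrm{loc}}(\R,L^\infty(M))$, the Dyson series provides a unique mild solution $\psi_V\in C^0(\R,\cS)$ for each $\psi_0\in\cS$. If $V$ is smooth, the propagator is bounded on every Sobolev space.

\begin{definition}
A smooth function or tensor field is \emph{nowhere flat} if there is no point at which it vanishes together with all its derivatives. The interaction is \emph{non-degenerate} if the mixed Hessian $\sM(x,y):=\nabla_x\nabla_y w(x,y)$ is nowhere flat on $M\times M$.
\end{definition}

\begin{thm}\label{thm:main}
Assume that $w$ is non-degenerate, or that $N=1$.
\begin{enumerate}
\item[(a)] For all $\psi_0,\psi_1\in\cS\cap C^\infty(X)$ there exist $T>0$ and $V\in C_c^\infty((0,T)\times M)$ with $\psi_V(T)=\psi_1$. That is, for every smooth $\psi_0\in\cS$,
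\[
\big\{\psi_V(t)\,\big|\,t\geq0,\ V\in C^\infty(\R\times M)\big\}=\cS\cap C^\infty(X).
\]
\item[(b)] For every $k\in\N$ there is $\sigma<\infty$ such that for all $\psi_0,\psi_1\in\cS\cap H^\sigma(X)$ there exist $T>0$ and $V\in C_c^k((0,T)\times M)$ with $\psi_V(T)=\psi_1$.
\end{enumerate}
\end{thm}

The proof occupies Section~\ref{sect:proof}. For analytic interactions the hypothesis cannot be weakened.

\begin{corol}
Let $N\geq2$ and let $M$ and $w$ be real-analytic. The conclusion of Theorem~\ref{thm:main}(a) holds if and only if $w$ is not of the form $v(x)+v(y)$.
\end{corol}
\begin{proof}
If $\sM$ is flat at one point, it vanishes identically. Then $w(x,y)=w(x,o)+w(o,y)-w(o,o)$ for any $o\in M$, which is of the stated form. Conversely, if $w$ has this form, the propagator is the $N$-th tensor power of a unitary on $L^2(M)$. It then preserves the set of Slater determinants, respectively of states $\varphi^{\otimes N}$.
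\end{proof}

The next statement shows that regularity of the target is needed, even if rough potentials are allowed.

\begin{prop}\label{prop:meagre}
Let $N\geq2$, $\psi_0\in\cS\cap C^\infty(X)$ and $0\leq\sigma<(N-1)d/2$. For every $T>0$, the states $\psi_V(t)\in H^\sigma(X)$ with $0\leq t\leq T$ and $V\in L^1([0,T],L^\infty(M))$ form a nowhere dense subset of $\cS\cap H^\sigma(X)$. The union of these sets over all $T$ is thus meagre.
\end{prop}
\begin{proof}
Let $K\subset L^2(X)$ be the closed convex hull of the products $\varphi_1\otimes\dots\otimes\varphi_N$ with $\|\varphi_j\|\leq1$. Expanding $\psi_0$ and $w$ in products of eigenfunctions of the Laplacian on $M$, we find $\psi_0\in CK$ and $WK\subset CK$ for some $C$. The propagator without interaction preserves $K$. The Dyson series in $W$ therefore gives $\psi_V(t)\in RK$ with $R=C\ue^{CT}$.

Suppose that $RK$ contains a non-empty open subset of $\cS\cap H^\sigma(X)$. Being convex and balanced, $K$ then contains a ball around zero in $\cH\cap H^\sigma(X)$. Hence
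\begin{equation}\label{eq:inj}
1\leq C\|G\|_{H^\sigma}\sup_{\varphi\in K}|\langle G,\varphi\rangle|\qquad\text{for all }G\in\cS\cap H^\sigma(X).
\end{equation}
We test this on a random state, as in~\cite{GFE}. Let $E_n$ be the span of the first $n$ eigenfunctions on $M$, and let $G$ be uniformly distributed on $\cS\cap E_n^{\otimes N}$. For large $n$ this sphere has dimension at least $cn^N$, so for fixed $\varphi\in K$ the probability that $|\langle G,\varphi\rangle|>t$ is at most $\exp(-cn^Nt^2)$. The supremum in~\eqref{eq:inj} is at most twice the maximum over products of elements of a $(2N)^{-1}$-net in the unit sphere of $E_n$, and $\ue^{Cn}$ such products suffice. For some $G$ the supremum is thus at most $Cn^{(1-N)/2}$. By Weyl's law $\|G\|_{H^\sigma}\leq Cn^{\sigma/d}$, which contradicts~\eqref{eq:inj} as $n\to\infty$.
\end{proof}

\begin{rem*}
We comment on the scope of Theorem~\ref{thm:main}.
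\begin{enumerate}
\item Time: For $N\geq2$, Proposition~\ref{prop:meagre} shows that no single time $T$ works for all smooth targets.
\item Interactions: The theorem covers every non-constant, even, analytic $w(x-y)$ on the torus, for instance a periodic soft Coulomb potential. It does not cover the singular Coulomb potential. We use that one-body potentials preserve the domains of all powers of the Hamiltonian, and this fails in the Coulomb case, cf.~\cite{FLLS}.
\item Euclidean space: We make no claim for $M=\R^d$. Lemma~\ref{lem:frame} needs a polynomial lower bound on a ground state in the region occupied by highly excited states, which a confining potential does not provide.
\end{enumerate}
\end{rem*}

\section{Proof of Theorem~\ref{thm:main}}\label{sect:proof}

As in~\cite{Ner10}, we steer every state to a ground state $\Phi$, first approximately and then exactly, and conclude by time reversal. The exact part consists of infinitely many steps of summable duration, in the manner of Lebeau and Robbiano~\cite{LR}. The $n$-th step removes the error at energies below $2^n$. It uses a weak, rapidly oscillating reference potential, in the presence of which a further one-body perturbation acts like an $N$-body potential. The idea of linearising around such an auxiliary trajectory comes from Coron's return method~\cite{Coron}.

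The main difficulty is that the reference potential moves the state by much more than the error it allows us to correct. We do not cancel this displacement. Instead we show that it is small in \emph{every} Sobolev norm (Lemma~\ref{lem:tame}). The displacements of all future steps can then be anticipated, by aiming at a smooth moving target that converges to $\Phi$.

\subsection{The ground state}

\begin{lemma}\label{lem:ground}
There is $V_*\in C^\infty(M)$ such that $H:=-\Delta+W+\widehat V_*$ is non-negative on $\cH$ and its kernel is spanned by one real, smooth, nowhere flat function $\Phi\in\cS$.
\end{lemma}
\begin{proof}
It is enough to make the lowest eigenvalue simple. We can then shift it to zero, choose the eigenfunction real, and apply strong unique continuation~\cite{Aron} on the connected manifold $X$.

For bosons simplicity holds by the Perron--Frobenius theorem. For fermions take a smooth $v\geq0$ that vanishes at exactly $N$ points and equals the squared distance to them nearby. By the harmonic approximation~\cite{HS}, the eigenvalues of $-\Delta+L^2v$ on $M$ satisfy $e_N=dL+o(L)$ and $e_{N+1}=(d+2)L+o(L)$ as $L\to\infty$. The lowest two eigenvalues of $-\Delta+L^2\widehat v$ on $\cH$ differ by $e_{N+1}-e_N$. Once this exceeds $2\|W\|_\infty$, the lowest one remains simple after adding $W$.
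\end{proof}

From now on a \emph{control} is a potential $V$ that is added to $V_*$. Let $\Pi_\lambda=1_{[0,\lambda]}(H)$. For $s\in\N_0$ and $\nu\geq1$ we equip $\cH_s=\cH\cap H^{2s}(X)$ with the norms
\[
\|\psi\|_{s,\nu}=\|(1+H/\nu)^s\psi\|,\qquad\|\psi\|_s=\|\psi\|_{s,1},
\]
and use the same symbols for the operator norms. By elliptic regularity and interpolation, $\|\psi\|_{s,\nu}$ is equivalent to $\sum_{j\leq2s}\nu^{-j/2}\|\psi\|_{H^j}$, uniformly in $\nu$. Thus, for multiplication by a symmetric function $F$,
\begin{equation}\label{eq:mult}
\|F\|_{C^j}\leq C_j\nu^{j/2}\ \text{ for all }j\quad\Longrightarrow\quad\|F\|_{s,\nu}\leq C_s\ \text{ for all }s.
\end{equation}

Fix an embedding $\iota$ of $M$ into a Euclidean space and define, using the Hilbert--Schmidt norm of $\sM$,
\[
Q(x)=\Phi(x)^2\prod_{l=1}^{N-1}|\sM(x_l,x_{l+1})|^2\prod_{i<j}|\iota(x_i)-\iota(x_j)|^2.
\]
Every factor is nowhere flat, and hence so is $Q$. This is the only use of non-degeneracy, and it has two consequences. First, $Q>0$ almost everywhere, since a smooth function is flat at every density point of its zero set. Second, by compactness, the jet of $Q$ of some order $r_0\geq1$ is bounded away from zero. Taylor's formula then gives
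\begin{equation}\label{eq:Q}
\sup_{\operatorname{dist}(p,x)<\rho}Q(p)\geq c\rho^{r_0}\qquad\text{for all }x\in X,\ 0<\rho\leq1.
\end{equation}

\subsection{Many-body potentials as commutators}

We first express an $N$-body bump function as a commutator whose length does not depend on the size of the bump. The identities~\eqref{eq:comm1} below are familiar from~\cite{DN,BP}; the interaction enters through~\eqref{eq:comm2}.

\begin{lemma}\label{lem:bump}
There are $m\in\N$, constants $c,C_j>0$, and a real multiple $P$ of an iterated Lie bracket in letters $Y_0,\dots,Y_m$, of degree $q_0$ in $Y_0$ and total degree $q_1\geq1$ in the other letters, with the following property. Let $p\in X$ and $0<\rho\leq cQ(p)$, and let $\cB$ be the product of the balls of radius $\rho$ around $p_1,\dots,p_N$. Then there are $v_1,\dots,v_m\in C^\infty(M,\R)$ such that
\[
P(-\ui H,-\ui\widehat v_1,\dots,-\ui\widehat v_m)=-\ui f,
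\]
where $f\geq0$ is a symmetric function supported in $\cB$ and its permutations, and
\begin{equation}\label{eq:bump}
\|v_i\|_{C^j}+\|f\|_{C^j}\leq C_j\rho^{-j},\qquad\int_{\cB}f\geq c\rho^{Nd}Q(p)^{Nd+1}.
\end{equation}
\end{lemma}
\begin{proof}
For real, smooth, symmetric functions $F,F'$ on $X$ we have
\begin{equation}\label{eq:comm1}
D_F:=\tfrac12[-\ui H,-\ui F]=\nabla F\cdot\nabla+\tfrac12\Delta F,\qquad[D_F,-\ui F']=-\ui\,\nabla F\cdot\nabla F'.
\end{equation}
Let $v,v'\in C^\infty(M,\R)$ have disjoint supports. The commutator of $D_{\widehat v'}$ with $H-W$ is a one-body differential operator with coefficients supported in $\operatorname{supp}v'$, so it commutes with $D_{\widehat v}$. Only $W$ contributes to the double commutator, and
\begin{equation}\label{eq:comm2}
[D_{\widehat v},[D_{\widehat v'},-\ui H]]=-\ui\widehat E,\qquad E(x,y)=\nabla v(x)\cdot\sM(x,y)\nabla v'(y).
\end{equation}

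For small $c$ the $N$ balls are disjoint and $\rho$ is less than one and less than the injectivity radius. Put $\sM_l=\sM(p_l,p_{l+1})$ and choose unit tangent vectors with $\xi_l\cdot\sM_l\eta_{l+1}=\|\sM_l\|$. Let $\eta_1$ be any unit vector at $p_1$, and let $A_l$ be a symmetric orthogonal map with $A_l\eta_l=\xi_l$. Fix a smooth $\zeta$, compactly supported in the unit ball and equal to one near zero. In normal coordinates $y$ at $p_1$, respectively $p_l$, set
\[
F_1=\zeta(y/\rho)\,\eta_1\cdot y,\qquad g_l=\tfrac12\zeta(y/\rho)\,y\cdot A_ly,\qquad g_l'=\tfrac12\zeta(y/\rho)(\eta_l\cdot y)^2.
\]
These are the functions $v_i$. Let $E_l$ be given by~\eqref{eq:comm2} with $v=g_l$ and $v'=g'_{l+1}$, and define for $l<N$
\[
F_{l+1}(x_1,\dots,x_{l+1})=\nabla_{x_l}F_l(x_1,\dots,x_l)\cdot\nabla_{x_l}E_l(x_l,x_{l+1}).
\]
The function $F_l$ is supported in the product of the first $l$ balls. Since the balls are disjoint, we have the first identity in
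\begin{equation}\label{eq:chain}
\widehat F_{l+1}=\nabla\widehat E_l\cdot\nabla\widehat F_l,\qquad f:=\nabla\widehat F_N\cdot\nabla\widehat F_N.
\end{equation}
By~\eqref{eq:comm1} and~\eqref{eq:comm2}, $-\ui f$ is the value of a bracket $P$ that depends only on $N$.

We have $\|E_l\|_{C^j}\leq C_j\rho^{2-j}$ and, by induction, $\|F_l\|_{C^j}\leq C_j\rho^{1-j}$. This gives the upper bounds. As $\nabla g_l$ and $\nabla g_l'$ vanish at $p_l$, the mixed Hessian of $E_l$ at $(p_l,p_{l+1})$ equals $A_l\sM_l\eta_{l+1}\eta_{l+1}^{T}$. By induction,
\[
\nabla_{x_l}F_l(p_1,\dots,p_l)=\|\sM_1\|\cdots\|\sM_{l-1}\|\,\eta_l.
\]
Hence $f(p)\geq cQ(p)$. Since $|\nabla f|\leq C/\rho$, we have $f\geq f(p)/2$ on a ball of radius $c\rho Q(p)$, which gives the lower bound.
\end{proof}

\begin{lemma}\label{lem:frame}
There is $\kappa\geq4$ such that for all large $\lambda$ there are $J\leq\lambda^\kappa$ functions $f_\alpha$, obtained from functions $v_{\alpha1},\dots,v_{\alpha m}$ as in Lemma~\ref{lem:bump}, with
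\begin{equation}\label{eq:dict}
\|v_{\alpha i}\|_{C^j}+\|f_\alpha\|_{C^j}\leq C_j\lambda^{\kappa j},
\end{equation}
and such that every real $G\in\ran\Pi_{\lambda^2}$ can be written as
\[
G=\Pi_{\lambda^2}\sum_{\alpha=1}^Ja_\alpha f_\alpha\Phi,\qquad a_\alpha\in\R,\quad\sum_\alpha|a_\alpha|\leq\lambda^\kappa\|G\|.
\]
\end{lemma}
\begin{proof}
By Sobolev embedding there is $\kappa_1>1$ such that $\|g\|_{C^1}\leq\lambda^{\kappa_1-1}$ for all normalised $g\in\ran\Pi_{\lambda^2}$. Cover $X$ by $O(\lambda^{\kappa_1Nd})$ balls of radius $\lambda^{-\kappa_1}$. By~\eqref{eq:Q}, each contains a point $p$ with $Q(p)\geq c\lambda^{-r_0\kappa_1}$. Apply Lemma~\ref{lem:bump} at these points with $\rho=\lambda^{-r_0\kappa_1-1}$. Since $|\Phi(p)|\geq cQ(p)$, we have $|\Phi|\geq c\lambda^{-r_0\kappa_1}$ on each of the resulting sets $\cB_\alpha$.

Let $g\in\ran\Pi_{\lambda^2}$ be real and normalised, and let $\alpha$ label a ball of the cover that contains a maximum of $|g|$. Then $|g|\geq\frac12\operatorname{vol}(X)^{-1/2}$ on $\cB_\alpha$. The function $g\Phi$ is symmetric and has constant sign on $\cB_\alpha$. By~\eqref{eq:bump},
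\[
|\langle g,f_\alpha\Phi\rangle|=N!\int_{\cB_\alpha}|g\Phi|f_\alpha\geq\lambda^{-\kappa}
\]
if $\kappa$ is large enough. By the separation theorem, the convex hull of the vectors $\pm\Pi_{\lambda^2}f_\alpha\Phi$ contains all real elements of $\ran\Pi_{\lambda^2}$ of norm at most $\lambda^{-\kappa}$.
\end{proof}

\subsection{Approximate controllability in Sobolev norms}

Let $\mathcal G$ be the group generated by the unitaries $\ue^{\ui tH}$, $t\in\R$, and $\ue^{\ui\widehat v}$, $v\in C^\infty(M,\R)$. Let $\fg$ be the real span of the operators $\ui U\widehat vU^{-1}$ with $U\in\mathcal G$. The elements of $\mathcal G$ and $\fg$ are bounded on every $\cH_s$.

\begin{lemma}\label{lem:vN}
The weak-$*$ closure $\fm$ of the complex span of $\fg$ contains every bounded operator on $\cH$.
\end{lemma}
\begin{proof}
The space $\fm$ is closed under adjoints and invariant under conjugation by $\mathcal G$. Differentiating the conjugation by $U\ue^{\ui t\widehat v}U^{-1}$ gives $[\fg,\fm]\subset\fm$. Hence $[\fm,\fm]\subset\fm$, and $\fm$ is invariant under conjugation by $\ue^A$ for $A\in\fg$.

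We first show that $\fm$ contains the algebra $\cD$ of multiplications by bounded symmetric functions. Let $F$ be one of the functions $\widehat E_l$, $\widehat F_N$ in~\eqref{eq:chain}. By the Jacobi identity, $D_F$ is a real linear combination of operators $\ad_{Z_1}\cdots\ad_{Z_n}(\ui\widehat v)$, where each $Z_j$ is $\ui H$ or $\ui$ times a one-body potential. On smooth vectors, such an operator is the mixed derivative at zero of
\[
(t_1,\dots,t_n)\mapsto\ue^{t_1Z_1}\cdots\ue^{t_nZ_n}\,\ui\widehat v\,\ue^{-t_nZ_n}\cdots\ue^{-t_1Z_1}\in\fg.
\]
Taking difference quotients, we find $A_j\in\fg$ with $A_j\psi\to D_F\psi$ for all smooth $\psi\in\cH$. Now $D_F$ generates the unitary group $\psi\mapsto(\operatorname{Jac}\theta_t)^{1/2}\psi\circ\theta_t$, where $\theta_t$ is the flow of $\nabla F$. Smooth vectors are invariant under this group and thus form a core. Convergence on a core implies $\ue^{tA_j}\to\ue^{tD_F}$ strongly~\cite[Thms.~VIII.21, VIII.25]{RS}, so conjugation by $\ue^{tD_F}$ preserves $\fm$. If $\fm$ contains a smooth function $F'$, it therefore contains $F'\circ\theta_t$ and $\nabla F\cdot\nabla F'$. Starting from $\widehat F_1\in\fm$ and using~\eqref{eq:chain}, we see that $\fm$ contains all the functions $f$ constructed in Lemma~\ref{lem:bump}.

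A trace-class operator annihilating $\fm$ acts on $\cD$ by integration against a symmetric $\varrho\in L^1(X)$, and $\int\varrho f=0$ for all these $f$. Letting $\rho\to0$ in~\eqref{eq:bump} shows that $\varrho$ vanishes at each of its Lebesgue points with $Q>0$. Thus $\varrho=0$, and $\cD\subset\fm$ by the Hahn--Banach theorem.

Next we show that $\fm$ is an algebra. Restriction to a fundamental domain for the permutations identifies $\cH$ with $L^2$ and $\cD$ with $L^\infty$, so $\cD$ is maximal abelian. This yields the following criterion: a bounded operator $C$ belongs to $\fm$ if $pCq\in\fm$ for all projections $p,q\in\cD$ with $pq=0$. Indeed, for each finite partition $1=\sum p_i$ in $\cD$ we then have $C-\sum p_iCp_i\in\fm$. Under refinement, the bounded net $\sum p_iCp_i$ has a weak-$*$ cluster point, which commutes with $\cD$ and thus lies in $\cD\subset\fm$.

Let $A,B\in\fm$ and $p,q$ be as above. Then $\fm$ contains $[p,[A,q]]=pAq+qAp$ and its commutator $pAq-qAp$ with $p$, so $pAq\in\fm$. By the criterion, $\fm$ is invariant under left and right multiplication by projections of $\cD$. Hence $pABq=[pA,Bq]\in\fm$, and the criterion gives $AB\in\fm$.

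So $\fm$ is a von Neumann algebra. Its commutant lies in $\cD$ and is invariant under conjugation by $\ue^{\ui tH}$. If $p$ is a projection in the commutant, then $\ue^{\ui tH}p\ue^{-\ui tH}$ is multiplication by a characteristic function. Thus $\ue^{\ui tH}p\Phi=\ue^{\ui tH}p\ue^{-\ui tH}\Phi$ is real, that is, $\sin(tH)p\Phi=0$ for all $t$. This means that $p\Phi$ is a multiple of $\Phi$. As $\Phi\neq0$ almost everywhere, $p$ is $0$ or $1$, and the bicommutant theorem proves the claim.
\end{proof}

\begin{prop}\label{prop:approx}
Let $s\in\N_0$ and $\psi_0\in\cS\cap\cH_s$. The states reached from $\psi_0$ by controls in $C_c^\infty((0,T)\times M)$, $T>0$, are dense in $\cS\cap\cH_s$ for the norm $\|\cdot\|_s$.
\end{prop}
\begin{proof}
Let $\cK$ be the closure of this set. It is invariant under the propagators of such controls, and under their strong limits in $\cH_s$. These limits include $\ue^{\ui\widehat v}$, by the Dyson series for the control $-\eps^{-1}\chi(t/\eps)v$ with $\chi\in C_c^\infty((0,1))$, $\int\chi=1$ and $\eps\to0$. They include $\ue^{-\ui tH}$ for all $t\in\R$, because $H$ has discrete spectrum, so that $\ue^{-\ui t_jH}\to1$ strongly along some sequence $t_j\to\infty$. Hence $\cK$ is invariant under $\mathcal G$. Using products of the unitaries $U\ue^{\ui t\widehat v}U^{-1}$, we obtain for all $\psi\in\cK$ and $A\in\fg$ a curve in $\cK$ of the form
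\begin{equation}\label{eq:curve}
\psi+tA\psi+o(t)\qquad\text{in }\cH_s.
\end{equation}

We claim that $\fg\psi$ is dense in the tangent space $\{\xi\in\cH_s\,|\,\re\langle\psi,\xi\rangle=0\}$. Let $G$ be an element of the dual space $\cH_{-s}$ with $\re\langle G,A\psi\rangle=0$ for all $A\in\fg$. Let $\chi$ be a real Schwartz function whose Fourier transform has compact support, put $E_j=1_{[j,j+1)}(H)$, and define
\[
\Gamma=\sum_{j,l}\int\chi(t)\,\big|\ue^{-\ui tH}E_j\psi\big\rangle\big\langle\ue^{-\ui tH}E_lG\big|\,\ud t.
\]
Only terms with $|j-l|\leq C$ contribute, so $\Gamma$ is of trace class by the Cauchy--Schwarz inequality. For $A\in\fg$,
\[
\tr A(\Gamma-\Gamma^*)=2\int\chi(t)\re\langle G,\ue^{\ui tH}A\ue^{-\ui tH}\psi\rangle\,\ud t=0.
\]
By Lemma~\ref{lem:vN}, $\Gamma=\Gamma^*$. Since $\chi$ is arbitrary, the coefficients of $\psi$ and $G$ in an eigenbasis of $H$ satisfy $\psi_a\overline{G_b}=G_a\overline{\psi_b}$ for all $a,b$. Hence $G\in\R\psi$, and the claim follows by the Hahn--Banach theorem.

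As $\cS\cap\cH_s$ is connected, it remains to show that $\cK$ is open in it. Let $\psi_*\in\cK$ and $\varphi\in\cS\cap\cH_s$. Ekeland's variational principle~\cite{Eke} gives $\psi\in\cK$ with $\eps:=\|\varphi-\psi\|_s\leq\|\varphi-\psi_*\|_s$ and
\begin{equation}\label{eq:Eke}
\|\varphi-\psi'\|_s\geq\eps-\tfrac14\|\psi'-\psi\|_s\qquad\text{for all }\psi'\in\cK.
\end{equation}
If $\varphi$ is close to $\psi_*$, then $\eps\|\psi\|_s<1$. Suppose that $\eps>0$. The vector $\varphi-\psi+\frac12\|\varphi-\psi\|^2\psi$ is tangent at $\psi$, so there is $A\in\fg$ with $\|A\psi-(\varphi-\psi)\|_s\leq\eps/2$. Along the curve~\eqref{eq:curve}, for $t\searrow0$, the left side of~\eqref{eq:Eke} is at most $\eps-t\eps/2+o(t)$, while the right side is at least $\eps-3t\eps/8+o(t)$. This is impossible, so $\varphi=\psi\in\cK$.
\end{proof}

\subsection{Trains of pulses}

To realise the bracket $P$ by a short pulse, we use a variant of the existence of non-singular controls~\cite{Sontag}.

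\begin{lemma}\label{lem:nil}
Let $r\in\N$, and consider the free associative real algebra on $Y_0,\dots,Y_m$ modulo words of length greater than $r$. There are $u,z\in C_c^\infty((0,1),\R^m)$ such that the solution of $\dot g_u=(Y_0+\sum_{i\geq1}u_iY_i)g_u$, $g_u(0)=1$, satisfies
\begin{equation}\label{eq:nil}
\int_0^1\sum_{i=1}^mz_i(t)\,g_u(t)^{-1}Y_i\,g_u(t)\,\ud t=P.
\end{equation}
\end{lemma}
\begin{proof}
Let $I$ be the span of all $\ad_{Y_{j_1}}\cdots\ad_{Y_{j_n}}Y_i$ with $n\geq0$ and $i\geq1$. This finite-dimensional space contains $P$ and is invariant under conjugation by every $g_u(t)$. For $T<1$ and $u\in C_c^\infty((0,T),\R^m)$, let $L\subset I$ be the span of the elements $g_u(t)^{-1}Y_ig_u(t)$ with $0\leq t\leq T$ and $i\geq1$. Choose $T$ and $u$ so that $\dim L$ is maximal.

Appending another control $u'$ of duration $t<1-T$ does not enlarge $L$. Hence $L':=g_u(T)Lg_u(T)^{-1}$ contains $g_{u'}(t)^{-1}Y_ig_{u'}(t)$. By approximation in $L^1$ this also holds for step functions $u'$, so
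\[
\ue^{-t_1\ad_{Z_1}}\cdots\ue^{-t_n\ad_{Z_n}}Y_i\in L'
\]
for small $t_j\geq0$ and all $Z_j\in Y_0+\operatorname{span}(Y_1,\dots,Y_m)$. Differentiating in the $t_j$ and using multilinearity in the $Z_j$ gives $L'=I$, and thus $L=I$. A linear form that annihilates the left side of~\eqref{eq:nil} for all $z$ annihilates $L$, so this expression takes every value in $I$.
\end{proof}

We now fix $k\in\N$. Constants may depend on $k$, but never on the large parameter $\lambda$. Take $\kappa$, $J$, $f_\alpha$, $v_{\alpha i}$ from Lemma~\ref{lem:frame}, set
\begin{equation}\label{eq:param}
r=q_0+(k+2)q_1,\qquad\mu=\lambda^{2\kappa},\qquad h=\mu^{-r-2},\qquad\ell=Jh\leq\mu^{-2},
\end{equation}
and let $u,z$ be given by Lemma~\ref{lem:nil} for this $r$. Let $g_\alpha(t)$ be the propagator obtained from the equation for $g_u$ by substituting
\[
Y_0=-\ui hH,\qquad Y_i=-\ui h^{k+2}\,\widehat v_{\alpha i},
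\]
and let $L_\alpha$ be the operator obtained in this way from the left side of~\eqref{eq:nil}. We claim that
\begin{equation}\label{eq:L}
\|L_\alpha\psi+\ui h^rf_\alpha\psi\|\leq C(h\mu)^{r+1}\|\psi\|_{r+1,\mu}=Ch^r\mu^{-1}\|\psi\|_{r+1,\mu}.
\end{equation}
To see this, put $Z=Y_0+\sum u_iY_i$ and integrate the identity $\frac{\ud}{\ud t}g_\alpha^{-1}Ag_\alpha=g_\alpha^{-1}[A,Z]g_\alpha$ repeatedly, $r$ times. This expresses $L_\alpha$ as a Lie polynomial of degree at most $r$, plus an integral of brackets of length $r+1$ conjugated by $g_\alpha$. The same calculation in the truncated algebra shows that the polynomial is $P$, whose value is $-\ui h^rf_\alpha$. By~\eqref{eq:mult} and~\eqref{eq:dict}, we have $\|g_\alpha(t)\|_{s,\mu}\leq C_s$ and $\|Y_j\psi\|_{s,\mu}\leq C_sh\mu\|\psi\|_{s+1,\mu}$ for all $j\geq0$. This bounds the remainder and proves~\eqref{eq:L}.

We run these $J$ pulses one after the other and repeat them with period $\ell$, with slowly varying amplitudes. An \emph{envelope} is a function $\omega=(\beta,\gamma_1,\dots,\gamma_J)\in C_c^\infty((-1,1),\R^{1+J})$, and $\|\omega\|_\infty$ is the largest supremum norm of its components. For $j\in\Z$ and $1\leq\alpha\leq J$ put $t_{j\alpha}=j\ell+(\alpha-1)h$, and define a smooth control by
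\[
V_\omega(t_{j\alpha}+ht)=h^{k+1}\sum_{i=1}^m\big(\beta(j\ell)u_i(t)+\gamma_\alpha(j\ell)z_i(t)\big)v_{\alpha i},\qquad0\leq t\leq1.
\]
Only one pulse is active at any time, so~\eqref{eq:mult} and~\eqref{eq:dict} give
\begin{equation}\label{eq:size}
\|V_\omega\|_{C^k(\R\times M)}\leq Ch\|\omega\|_\infty,\qquad\int_\R\|\widehat V_\omega(t)\|_{s,\mu}\,\ud t\leq C_sh\|\omega\|_\infty.
\end{equation}
Let $S_\omega$ be the propagator in the interaction picture, i.e.\ the time-ordered exponential of $-\ui\ue^{\ui tH}\widehat V_\omega(t)\ue^{-\ui tH}$ over $\R$.

The following lemma is the central estimate. It says that the energy transferred by a train is governed by the frequency $\nu$ of its envelope, and not by the much larger frequencies of the pulses.

\begin{lemma}\label{lem:tame}
Let $\nu\geq1$ and $0\leq\delta\leq1$, and let $\omega,\omega'$ be envelopes with
\[
\|\partial_t^j\omega\|_\infty\leq C_j\nu^j,\qquad\|\partial_t^j(\omega-\omega')\|_\infty\leq C_j\delta\nu^j\qquad\text{for all }j\geq0.
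\]
Then $\|S_\omega-S_{\omega'}\|_{s,\nu}\leq C_sh\delta$ for all $s\in\N_0$, with constants independent of $\lambda$, $\nu$ and $\delta$.
\end{lemma}
\begin{proof}
Let $D=S_\omega-S_{\omega'}$. The Dyson series and~\eqref{eq:size} give
\begin{equation}\label{eq:Dmu}
\|D\|_{s,\mu}\leq C_sh\delta\qquad\text{for all }s,
\end{equation}
which settles the case $s=0$. Let $D(t)$ be the same difference for the translated envelopes $\omega(\cdot-t)$ and $\omega'(\cdot-t)$. As $V_\omega$ is linear in $\omega$, termwise differentiation of the Dyson series gives $\|\partial_t^jD(t)\|\leq C_jh\delta\nu^j$. For $t\in\ell\Z$, translating the envelope translates the whole control, so $D(t)=\ue^{\ui tH}D\ue^{-\ui tH}$. Write $\mathcal TA=\ue^{\ui\ell H}A\ue^{-\ui\ell H}-A$. Then $\mathcal T^jD$ is a finite difference of $D(t)$ of order $j$ and step $\ell$, whence
\begin{equation}\label{eq:diff}
\|\mathcal T^jD\|\leq C_jh\delta(\ell\nu)^j.
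\end{equation}

Let $\pi_0=\Pi_\nu$ and $\pi_p=\Pi_{2^p\nu}-\Pi_{2^{p-1}\nu}$ for $p\geq1$. We show that
\begin{equation}\label{eq:block}
\|\pi_pD\pi_q\|\leq C_jh\delta\,2^{-j(p-q)}\qquad\text{for }p\geq q+2\text{ and all }j.
\end{equation}
Suppose first that $2^p\nu\ell\leq1$. For $0\leq x\leq1$ we have $\frac34x\leq|\ue^{\ui x}-1|\leq x$. Every operator $A=\pi_pA\pi_q$ therefore satisfies
\begin{align*}
\|\mathcal TA\|&=\|(\ue^{\ui\ell H}-1)A-A(\ue^{\ui\ell H}-1)\|\\
&\geq\big(\tfrac34\,2^{p-1}-2^{p-2}\big)\ell\nu\|A\|=2^{p-3}\ell\nu\|A\|.
\end{align*}
The map $\mathcal T$ commutes with $A\mapsto\pi_pA\pi_q$. Applying this inequality $j$ times and using~\eqref{eq:diff}, we obtain $\|\pi_pD\pi_q\|\leq C_jh\delta2^{-jp}$.

If instead $2^p\nu\ell>1$, then $2^p\nu\geq\mu^2$ by~\eqref{eq:param}, so $\mu/(2^p\nu)\leq2^{-p/2}$. Now~\eqref{eq:Dmu} with $s=2j$ gives
\[
\|\pi_pD\pi_q\|\leq C_jh\delta\Big(\frac{\mu+2^q\nu}{2^{p-1}\nu}\Big)^{2j}\leq C_j'h\delta\,2^{-j(p-q)}.
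\]
This proves~\eqref{eq:block}. Together with $\|D\|\leq Ch\delta$, it yields
\[
2^{s(p-q)}\|\pi_pD\pi_q\|\leq C_sh\delta\,2^{-|p-q|}
\]
for all $p,q$ and $s\geq1$. Since $\|\psi\|_{s,\nu}^2$ is equivalent to $\sum_p4^{sp}\|\pi_p\psi\|^2$, Schur's test finishes the proof.
\end{proof}

\subsection{One step of the iteration}

For large $n\in\N$ we take $\lambda=\lambda_n=2^n$ and $\tau=n^{-2}$. Fix $\chi\in C_c^\infty((-1,1))$ with $\chi=1$ on $[-\frac12,\frac12]$. The \emph{reference train} has the envelope $(\beta,0)$ with $\beta(t)=\chi(t/\tau)$, and we write $R=S_{(\beta,0)}$. Its propagator over the interval $[-2\tau,2\tau]$ is
\[
\cR_n=\ue^{-2\ui\tau H}R\,\ue^{-2\ui\tau H}.
\]
We apply Lemma~\ref{lem:tame} with $\omega'=0$ and $\delta=1$, once for $\nu=\lambda$ and once for $\nu=1/\tau$. This gives
\begin{equation}\label{eq:R}
\|R-1\|_{s,\lambda}\leq C_sh,\qquad\|R-1\|_s\leq C_sh\tau^{-s}\leq C_s'\mu^{-1}.
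\end{equation}
Each $R^{-1}$ is bounded on $\cH_s$, and for all but finitely many $n$ it is given there by a Neumann series. Hence also
\begin{equation}\label{eq:Rinv}
\|\cR_n^{-1}-\ue^{4\ui\tau H}\|_s\leq C_s\mu^{-1}.
\end{equation}
Define the exponent $b$, which depends on $k$ but not on $n$, by $\lambda^b=h^{-2r}\mu^3$.

\begin{prop}\label{prop:step}
Given numbers $A_s$, $s\in\N_0$, there are constants $C_s$ such that the following holds for all large $n$. Let $\Theta,\psi\in\cS$ satisfy
\[
\|\Theta-\Phi\|_s\leq A_s\mu^{-1}\ \text{ for all }s,\qquad\|\psi-\Theta\|\leq\lambda^{-b}.
\]
Then there is a control $V\in C_c^\infty((-2\tau,2\tau)\times M)$ with $\|V\|_{C^k}\leq\lambda^{-1}$, whose propagator $U$ over $[-2\tau,2\tau]$ satisfies
\begin{equation}\label{eq:step}
\|U\psi-\cR_n\Theta\|_{s,2\lambda}\leq\big(\tfrac34\big)^s\big(1+C_s\lambda^{-1}\big)\|\psi-\Theta\|_{s,\lambda}
\end{equation}
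for every $s$ with $\psi\in\cH_s$.
\end{prop}
\begin{proof}
The hypotheses and all norms are invariant under $\ue^{\ui tH}$. It thus suffices to find $\gamma$, supported in $(-\tau,\tau)$ and uniformly bounded, such that~\eqref{eq:step} holds with $S=S_{(\beta,\gamma)}$ and $R$ in place of $U$ and $\cR_n$. The bound on $V$ then follows from~\eqref{eq:size}. Put
\[
\xi=\psi-\Theta,\qquad G=-\Pi_\lambda\xi+\re\langle\Phi,\xi\rangle\Phi.
\]
Then $\|G\|\leq\|\xi\|$, the functions $\re G$ and $\im G$ lie in $\ran\Pi_\lambda$, and $\re G$ is orthogonal to $\Phi$. We will choose $\gamma$ so that $(S-R)\Theta$ is close to $G$.

We begin with the linearised problem for $N$-body potentials. Let $\varphi\in C_c^\infty((-1,1))$ be even and non-negative with $\int\varphi=1$. The Schwartz function $\widetilde\varphi(E)=\int\ue^{\ui tE}\varphi(t)\,\ud t$ is real and at least $\frac12$ on $[0,1]$. By Lemma~\ref{lem:frame} there are real combinations $f=\sum a_\alpha f_\alpha$ and $f^*=\sum a_\alpha^*f_\alpha$ with $\sum(|a_\alpha|+|a_\alpha^*|)\leq C\lambda^\kappa\|G\|$ and
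\[
\Pi_{\lambda^2}f\Phi=-\widetilde\varphi(H/\lambda)^{-1}\im G,\qquad\Pi_{\lambda^2}f^*\Phi=-H^{-1}\widetilde\varphi(H/\lambda)^{-1}\re G.
\]
Set $\eta_\alpha(t)=a_\alpha\lambda\varphi(\lambda t)+a_\alpha^*\lambda^2\varphi'(\lambda t)$. Since $\kappa\geq4$,
\begin{equation}\label{eq:eta}
\sum_\alpha\|\partial_t^j\eta_\alpha\|_\infty\leq C_j\lambda^{\kappa+2+j}\|G\|\leq C_j\mu\lambda^{j-2}\|G\|.
\end{equation}
As $(1+E)\widetilde\varphi(E/\lambda)$ is smaller than any power of $\lambda^{-1}$ for $E>\lambda^2$, we have in $\cH$
\begin{equation}\label{eq:lin}
-\ui\sum_\alpha\int\eta_\alpha(t)\ue^{\ui tH}f_\alpha\Phi\,\ud t=\widetilde\varphi(H/\lambda)\big({-\ui f\Phi-Hf^*\Phi}\big)=G+O(\lambda^{-2}\|G\|).
\end{equation}

Now take $\gamma_\alpha=\ell h^{-r}\eta_\alpha$ and $\delta=h^{-r}\mu\|G\|$. Then $\|\partial_t^j\gamma\|_\infty\leq C_j\delta\lambda^j$, and the choice of $b$ gives $\delta^2\leq\mu^{-1}\|G\|$. Lemma~\ref{lem:tame} with $\nu=\lambda$ yields
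\begin{equation}\label{eq:crude}
\|S-R\|_{s,\lambda}\leq C_s\delta\leq C_s\lambda^{b/2}\|G\|\leq C_s\lambda^{-1}.
\end{equation}
Let $R(t)$ be the time-ordered exponential of the reference train up to time $t$, and put $\Omega_{j\alpha}=\ue^{-\ui t_{j\alpha}H}R(t_{j\alpha})$. For large $n$ we have $\beta=1$ on the support of $\gamma$. Duhamel's formula, applied twice, therefore gives in operator norm
\[
S-R=\sum_{j,\alpha}\gamma_\alpha(j\ell)\,R\,\Omega_{j\alpha}^{-1}L_\alpha\Omega_{j\alpha}+O(\delta^2).
\]
By~\eqref{eq:size}, the hypothesis on $\Theta$, and $H\Phi=0$,
\[
\|\Omega_{j\alpha}\Theta\|_{r+1,\mu}\leq C,\qquad\|\Omega_{j\alpha}\Theta-\Phi\|\leq C\mu^{-1},\qquad\|R\,\Omega_{j\alpha}^{-1}-\ue^{\ui t_{j\alpha}H}\|\leq C\mu^{-1}.
\]
Moreover, $\|f_\alpha\|_\infty\leq C$ by~\eqref{eq:dict}, and $\sum_{j,\alpha}\ell|\eta_\alpha(j\ell)|\leq C\mu\lambda^{-2}\|G\|$ by~\eqref{eq:eta}. Inserting~\eqref{eq:L}, we find
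\[
(S-R)\Theta=-\ui\sum_{j,\alpha}\ell\,\eta_\alpha(j\ell)\,\ue^{\ui t_{j\alpha}H}f_\alpha\Phi+O(\lambda^{-2}\|G\|).
\]
Since $t_{j\alpha}\in[j\ell,(j+1)\ell]$ and $\|Hf_\alpha\Phi\|\leq C\mu$, this sum differs from the left side of~\eqref{eq:lin} by at most
\[
C\ell\sum_\alpha\big(\|\partial_t\eta_\alpha\|_\infty+\mu\|\eta_\alpha\|_\infty\big)\leq C\ell\mu^2\lambda^{-2}\|G\|\leq C\lambda^{-2}\|G\|.
\]
We have thus shown that $\|(S-R)\Theta-G\|\leq C\lambda^{-2}\|G\|$. By~\eqref{eq:crude}, the same vector has $\|\cdot\|_{s',\lambda}$-norm at most $C_{s'}\lambda^{b/2}\|G\|$ for every $s'$. The exponent $b/2$ does not depend on $s'$, so interpolation with $s'$ much larger than $s$ gives
\begin{equation}\label{eq:hit}
\|(S-R)\Theta-G\|_{s,\lambda}\leq C_s\lambda^{-1}\|G\|.
\end{equation}

Finally, $\|\psi\|=\|\Theta\|$ implies $\re\langle\Theta,\xi\rangle=-\frac12\|\xi\|^2$, and so $|\re\langle\Phi,\xi\rangle|\leq C\lambda^{-1}\|\xi\|$. In the identity
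\begin{align*}
S\psi-R\Theta={}&(1-\Pi_\lambda)\xi+\re\langle\Phi,\xi\rangle\Phi+(R-1)\xi\\
&+(S-R)\xi+\big((S-R)\Theta-G\big),
\end{align*}
every term but the first has $\|\cdot\|_{s,\lambda}$-norm at most $C_s\lambda^{-1}\|\xi\|_{s,\lambda}$, by~\eqref{eq:R}, \eqref{eq:crude} and~\eqref{eq:hit}. For the first term we use $1+x/2\leq\frac34(1+x)$ for $x\geq1$, which gives $\|(1-\Pi_\lambda)\xi\|_{s,2\lambda}\leq(\frac34)^s\|\xi\|_{s,\lambda}$. As $\|\cdot\|_{s,2\lambda}\leq\|\cdot\|_{s,\lambda}$, this proves~\eqref{eq:step}.
\end{proof}

\subsection{Conclusion}

We now indicate the dependence on $k$ by writing $\cR_{k,n}$ and $b_k$. Note that $\mu_n=\lambda_n^{2\kappa}$ does not depend on $k$. By~\eqref{eq:Rinv} and $H\Phi=0$,
\[
\|\cR_{k,n}^{-1}\|_s\leq1+C_s\mu_n^{-1},\qquad\|\cR_{k,n}^{-1}\Phi-\Phi\|_s\leq C_s\mu_n^{-1}.
\]
Since $\mu_n$ grows geometrically, the \emph{moving targets}
\[
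\Phi_{k,n}=\lim_{n'\to\infty}\cR_{k,n}^{-1}\cdots\cR_{k,n'-1}^{-1}\Phi
\]
exist in every $\cH_s$. To pass from $k$ to $k+1$ we also need
\[
\Theta_{k,n}^{n'}=\cR_{k,n}^{-1}\cdots\cR_{k,n'-1}^{-1}\Phi_{k+1,n'},\qquad n\leq n',
\]
where $\Theta_{k,n'}^{n'}=\Phi_{k+1,n'}$. In both families, $\cR_{k,n}$ maps the $n$-th member to the next one. Summing geometric series, we find numbers $A_s$, depending on $k$ but not on $n$ or $n'$, such that
\[
\|\Phi_{k,n}-\Phi\|_s+\|\Theta_{k,n}^{n'}-\Phi\|_s\leq A_s\mu_n^{-1}.
\]
Moreover, $\Theta_{k,n}^{n'}\to\Phi_{k,n}$ in every $\cH_s$ as $n'\to\infty$.

Choose $s_k$ with $(\frac34)^{s_k}\leq2^{-b_k-1}$. Then choose $n_k$ so that for $n\geq n_k$ Proposition~\ref{prop:step} applies with these $A_s$, and $C_{s_k}\lambda_n^{-1}\leq1$. By~\eqref{eq:step}, if
\begin{equation}\label{eq:basin}
\|\psi-\Theta\|_{s_k,\lambda_n}<\lambda_n^{-b_k}
\end{equation}
holds for the $n$-th member $\Theta$ of one of the two families, then it holds again after one step, with $n+1$ in place of $n$. For $n\geq n_k$, let $\mathcal O_{k,n}$ be the set of $\psi\in\cS\cap\cH_{s_k}$ that satisfy~\eqref{eq:basin} with $\Theta=\Phi_{k,n}$. It is open and non-empty, so by Proposition~\ref{prop:approx} it can be reached from every state in $\cS\cap\cH_{s_k}$.

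\begin{lemma}\label{lem:null}
Every state in $\cS\cap\cH_{s_k}$ can be steered to $\Phi$ in some finite time $T$ by a control $V\in C^k(\R\times M)$ supported in $[0,T]\times M$. If the state is smooth, $V$ can be chosen smooth.
\end{lemma}
\begin{proof}
We first move the state into $\mathcal O_{k,n_k}$. Then we apply Proposition~\ref{prop:step} with $\Theta=\Phi_{k,n}$ for $n=n_k,n_k+1,\dots$ on consecutive time intervals. Their total length $\sum4n^{-2}$ is finite, and the sum of the controls converges in $C^k$. The state at the beginning of the $n$-th step lies in $\mathcal O_{k,n}$, so it converges to $\Phi$ in $\cH$. Since the solution is continuous in time, it equals $\Phi$ at the final time.

For the second claim, let $\psi\in\mathcal O_{k,n}$ be smooth. We show that finitely many steps lead from $\psi$ into $\mathcal O_{k+1,n'}$ for some $n'>n$ with $n'\geq n_{k+1}$. For large $n'$, condition~\eqref{eq:basin} holds with $\Theta=\Theta_{k,n}^{n'}$. We can thus perform the steps $n,\dots,n'-1$ along this family, and arrive at a smooth state $\psi'$. The estimate~\eqref{eq:step} holds for all $s$ simultaneously, and $\prod_j(1+C_s\lambda_j^{-1})$ is finite. With $s=s_{k+1}$ we obtain
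\[
\|\psi'-\Phi_{k+1,n'}\|_{s,\lambda_{n'}}\leq C\big(\tfrac34\big)^{s(n'-n)}\leq C'\,2^{-n'}\lambda_{n'}^{-b_{k+1}},
\]
where $C$ and $C'$ depend on $\psi$, $k$ and $n$, but not on $n'$. Hence $\psi'\in\mathcal O_{k+1,n'}$ for large $n'$.

We now start in $\mathcal O_{1,n_1}$ and repeat this for $k=1,2,\dots$. Every index $n\geq n_1$ is used exactly once, so the total time is finite. For each fixed $k$, the control of the $n$-th step has $C^k$-norm at most $2^{-n}$ for all but finitely many $n$. The sum of the controls is therefore smooth. At each passage from $k$ to $k+1$ we may take $n'$ so large that $\|\psi'-\Phi\|\leq1/k$, so the final state is again $\Phi$.
\end{proof}

It remains to join two such trajectories. Let $\psi_0,\psi_1\in\cS$ be smooth, or elements of $H^\sigma(X)$ with $\sigma=2s_k$. We first switch on $V_*$ by the potential $\vartheta(t)V_*$, $0\leq t\leq1$, where $\vartheta$ is smooth, zero near $0$ and one near $1$. This preserves the regularity of the state. Followed by Lemma~\ref{lem:null}, it gives potentials $V_0$ on $[0,T_0]$ and $V_1$ on $[0,T_1]$ for which~\eqref{eq:SE} takes $\psi_0$, respectively $\overline{\psi_1}$, to $\Phi$.

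If $\psi(t)$ solves the equation with potential $V_1(t)$, then $\overline{\psi(T_1-t)}$ solves it with potential $V_1(T_1-t)$. As $\Phi$ is real, the latter potential takes $\Phi$ to $\psi_1$. Set $T=T_0+T_1$, and let $V(t)=V_0(t)$ for $t\leq T_0$ and $V(t)=V_1(T-t)$ for $t\geq T_0$. At $t=T_0$ both pieces agree with $V_*$ to infinite order, respectively to order $k$, and $V$ vanishes near $0$ and $T$. So $V$ has the required regularity and $\psi_V(T)=\psi_1$. Theorem~\ref{thm:main} is proved. \qed

\begin{thebibliography}{99}
\small
\bibitem{Aron} N.~Aronszajn. A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order. \emph{J. Math. Pures Appl.} 36 (1957).
\bibitem{BMS} J.~M.~Ball, J.~E.~Marsden, M.~Slemrod. Controllability for distributed bilinear systems. \emph{SIAM J. Control Optim.} 20 (1982).
\bibitem{Bea} K.~Beauchard. Local controllability of a 1-D Schrödinger equation. \emph{J. Math. Pures Appl.} 84 (2005).
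\bibitem{BL1} K.~Beauchard, C.~Laurent. Local controllability of 1D linear and nonlinear Schrödinger equations with bilinear control. \emph{J. Math. Pures Appl.} 94 (2010).
\bibitem{BL2} K.~Beauchard, C.~Laurent. Local exact controllability of the 2D-Schrödinger-Poisson system. \emph{J. Éc. polytech. Math.} 4 (2017).
\bibitem{BP} K.~Beauchard, E.~Pozzoli. Small-time approximate controllability of bilinear Schrödinger equations and diffeomorphisms. arXiv:2410.02383.
\bibitem{BDP} R.~Buffe, A.~Duca, H.~Parada. Saturating spaces for the squared-gradient nonlinearity on compact Riemannian manifolds via Nash embeddings. arXiv:2610.29952.
\bibitem{CMSB} T.~Chambrion, P.~Mason, M.~Sigalotti, U.~Boscain. Controllability of the discrete-spectrum Schrödinger equation driven by an external field. \emph{Ann. Inst. H. Poincaré Anal. Non Linéaire} 26 (2009).
\bibitem{Coron} J.-M.~Coron. \emph{Control and Nonlinearity}. American Mathematical Society, 2007.
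\bibitem{DNBT} J.~L.~Dodd, M.~A.~Nielsen, M.~J.~Bremner, R.~T.~Thew. Universal quantum computation and simulation using any entangling Hamiltonian and local unitaries. \emph{Phys. Rev. A} 65 (2002), 040301.
\bibitem{DN} A.~Duca, V.~Nersesyan. Bilinear control and growth of Sobolev norms for the nonlinear Schrödinger equation. arXiv:2101.12103.
\bibitem{Eke} I.~Ekeland. On the variational principle. \emph{J. Math. Anal. Appl.} 47 (1974).
\bibitem{FLLS} S.~Fournais, J.~Lampart, M.~Lewin, T.~Østergaard Sørensen. Coulomb potentials and Taylor expansions in time-dependent density-functional theory. \emph{Phys. Rev. A} 93 (2016), 062510.
\bibitem{GFE} D.~Gross, S.~T.~Flammia, J.~Eisert. Most quantum states are too entangled to be useful as computational resources. \emph{Phys. Rev. Lett.} 102 (2009), 190501.
\bibitem{HS} B.~Helffer, J.~Sjöstrand. Multiple wells in the semi-classical limit I. \emph{Comm. Partial Differential Equations} 9 (1984).
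\bibitem{Lampart} J.~Lampart. A remark on the attainable set of the Schrödinger equation. \emph{Evol. Equ. Control Theory} 10 (2021).
\bibitem{LLO} A.~B.~Lauritsen, M.~Lewin, J.~Oldenburg. The inverse problem of time-dependent density functional theory on the torus. arXiv:2609.08984.
\bibitem{LR} G.~Lebeau, L.~Robbiano. Contrôle exact de l'équation de la chaleur. \emph{Comm. Partial Differential Equations} 20 (1995).
\bibitem{MBW} N.~T.~Maitra, K.~Burke, C.~Woodward. Memory in time-dependent density functional theory. \emph{Phys. Rev. Lett.} 89 (2002), 023002.
\bibitem{MN} M.~Morancey, V.~Nersesyan. Simultaneous global exact controllability of an arbitrary number of 1D bilinear Schrödinger equations. \emph{J. Math. Pures Appl.} 103 (2015).
\bibitem{Ner10} V.~Nersesyan. Global approximate controllability for Schrödinger equation in higher Sobolev norms and applications. \emph{Ann. Inst. H. Poincaré Anal. Non Linéaire} 27 (2010).
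\bibitem{Ner26} V.~Nersesyan. Small-time global exact controllability of nonlinear Schrödinger equations on the circle with bilinear controls. arXiv:2611.29575.
\bibitem{RS} M.~Reed, B.~Simon. \emph{Methods of Modern Mathematical Physics I: Functional Analysis}. Academic Press, 1980.
\bibitem{Sontag} E.~D.~Sontag. Universal nonsingular controls. \emph{Systems Control Lett.} 19 (1992).
\end{thebibliography}

\end{document}
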